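\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\calS}{\mathcal S}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[QS co-Hopfian Menger curves at infinity]{Quasisymmetrically co-Hopfian Menger curves\\ as boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of each of Bourdon's hyperbolic buildings is quasisymmetrically co-Hopfian. Thus there are quasisymmetrically co-Hopfian Menger curves which are Loewner spaces and boundaries of hyperbolic groups. This answers questions of Kapovich and Lukyanenko and strengthens a theorem of Hakobyan. More generally, every coarse embedding between two of these buildings either strictly increases the conformal dimension or is at bounded distance from an isometry.
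\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{QS co-Hopfian Menger curves}
A metric space is called \emph{quasisymmetrically (QS) co-Hopfian} if it has no quasisymmetric map onto a proper subset of itself. Spheres have this property for topological reasons. The Sierpi\'nski carpet and the Menger curve contain many copies of themselves, so for them it depends on the metric. Merenkov \cite{Mer} found a QS co-Hopfian metric on the carpet, and Hakobyan \cite{Hak} found such metrics on the Menger curve and on the higher dimensional Sierpi\'nski spaces. These examples are built from slits. Outside a family of zero modulus all their curves are vertical, and this forces QS embeddings to preserve a fibration.

The motivation for these constructions came from hyperbolic groups. Kapovich and Lukyanenko \cite[Problem 1.11]{KL} asked whether the boundary of a hyperbolic group can be QS co-Hopfian without being topologically co-Hopfian, and in particular whether it can be a QS co-Hopfian carpet or Menger curve. The question is recorded as open in \cite{Hak}. In \cite[Problem 1.12]{KL} they asked specifically about the following spaces.

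For integers $p\geq5$ and $q\geq3$, let $I_{p,q}$ be Bourdon's building \cite{Bou}. Its chambers are regular right-angled hyperbolic $p$-gons, and its vertex links are complete bipartite graphs $K_{q,q}$. The hyperbolic group
\[
\Gamma_{p,q}=\langle s_i,\ i\in\mathbb Z/p \mid s_i^q=[s_i,s_{i+1}]=1\rangle
\]
acts on it properly and cocompactly. The boundary $\partial I_{p,q}=\partial\Gamma_{p,q}$ is a Menger curve of conformal dimension
\[
Q(p,q)=1+\frac{\log(q-1)}{\operatorname{arccosh}((p-2)/2)} .
\]

\begin{theorem}\label{thm:menger}
For all $p\geq5$ and $q\geq3$ the Menger curve $\partial\Gamma_{p,q}$ is QS co-Hopfian. Moreover, every QS embedding of it into itself is induced by an isometry of $I_{p,q}$.
\end{theorem}

This settles Problem 1.12 of \cite{KL}, and Problem 1.11 apart from the case of the carpet. In contrast with the slit spaces, these Menger curves are Loewner spaces \cite{BP99}, so there is no fibration singled out by modulus. Their conformal dimensions are dense in $(1,\infty)$.

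\subsection{Coarse embeddings}
Theorem \ref{thm:menger} says that quasi-isometric embeddings of $I_{p,q}$ into itself are coarsely onto. We prove this for a much larger class of maps. A map $\varphi$ between quasi-geodesic spaces is a \emph{coarse embedding} if
\begin{equation}\label{eq:coarse}
\alpha(d(x,y))\leq d(\varphi(x),\varphi(y))\leq L\,d(x,y)+L
\end{equation}
for a constant $L$ and a nondecreasing function $\alpha$ tending to infinity. The inclusion of a finitely generated subgroup is an example, however distorted the subgroup is. A coarse embedding need not extend continuously to the boundary.

By work of Pansu \cite{Pan} and of Hume, Mackay and Tessera \cite{HMT}, a coarse embedding $I_{p,q}\to I_{p',q'}$ can exist only if $Q(p,q)\leq Q(p',q')$. There are many embeddings between different buildings; see Bader, Bensaid and Petyt \cite{BBP} for recent constructions. We determine the case of equality.

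\begin{theorem}\label{thm:buildings}
If $Q(p',q')\leq Q(p,q)$ and $\varphi:I_{p,q}\to I_{p',q'}$ is a coarse embedding, then $(p',q')=(p,q)$ and $\varphi$ is at bounded distance from an isometry.
\end{theorem}

For maps already known to be quasi-isometries this is the rigidity theorem of Bourdon and Pajot \cite{BP00} and Xie \cite{Xie}, which we use. What we add is that surjectivity and the linear lower bound on distances are automatic.

\begin{corollary}\label{cor:subgroups}
If $\Gamma_{p,q}$ embeds coarsely in a finitely generated subgroup $H\leq\Gamma_{p,q}$, then $H$ has finite index. In particular, no finite index subgroup of $\Gamma_{p,q}$ is isomorphic to a subgroup of infinite index.
\end{corollary}

Stark and Woodhouse \cite{SW} showed that the last property fails for some one-ended hyperbolic groups. Their conjecture predicts it for those which, like $\Gamma_{p,q}$, have trivial JSJ decomposition.

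\subsection{Loewner groups}
The theorems above follow from a general result. We call a hyperbolic group $G$ \emph{$Q$-Loewner}, where $Q>1$, if $\partial G$ is QS equivalent to an Ahlfors $Q$-regular space supporting a $(1,Q)$-Poincar\'e inequality. By \cite{BK05,HK} this holds exactly when the Ahlfors regular conformal dimension of $\partial G$ equals $Q$ and is attained. We call $G$ \emph{rigid} if all QS homeomorphisms of $\partial G$ are quasi-M\"obius with a common distortion function.

\begin{theorem}\label{thm:main}
Let $G$ be a $Q$-Loewner hyperbolic group, and let $G'$ be a hyperbolic group whose boundary is QS equivalent to an Ahlfors $Q$-regular space. Suppose $\varphi:G\to G'$ is a coarse embedding.
\begin{enumerate}
\item[(a)] The groups $G$ and $G'$ are quasi-isometric.
\item[(b)] If $G$ is rigid, or if $Q<2$, then $\varphi$ itself is a quasi-isometry.
\end{enumerate}
In particular, if $G$ is rigid or $Q<2$, then $\partial G$ is QS co-Hopfian.
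\end{theorem}

The proof has three parts. In Section \ref{sec:boundary} we show that a coarse embedding has a measurable boundary map, which is a Sobolev map and is bi-Lipschitz on pieces. In Section \ref{sec:distortion} we bound the infinitesimal distortion of such a map by a constant \emph{independent of the map}. In Section \ref{sec:onto} we use this independence to compose a map with itself arbitrarily often, returning to a base point by a group element after each step. A map which is not a quasi-isometry would then produce too many disjoint sets in a fixed ball. Section \ref{sec:prelim} contains background, Section \ref{sec:proofs} derives the results stated above, and Section \ref{sec:remarks} lists remaining questions.

Several ingredients have precedents. Boundary values of functions with $p$-summable gradient come from the theory of $\ell^p$-cohomology \cite{BP03,Pan}, and their relation to Sobolev spaces at the critical exponent is studied in \cite{BSa}. Lemma \ref{lem:mass} adapts a truncation argument of Koskela and Mal\'y \cite{KM}. The blow-up in Section \ref{sec:distortion} follows Bonk and Kleiner \cite{BK02}, and our centers are a coarse version of the barycenters in \cite{DE}. The last step is modeled on the classical proof that an isometric self-embedding of a compact space is onto.

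\section{Background and Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:onto} the groups $G$ and $G'$ are as in Theorem \ref{thm:main}. We write $Z$ and $Z'$ for their boundaries, with $Q$-regular metrics of diameter $1$ as in the hypotheses. Both metrics are denoted by $d$, and both Hausdorff $Q$-measures by $\mu$, so $\mu(B(z,r))\asymp r^Q$ for $r\leq2$. The mean of $v$ over a set $B$ is $\av vB$.

\subsection{Sobolev functions}
Let $W$ be the space of bounded Borel functions on $Z$ which agree a.e.\ with a function in the Newtonian space $N^{1,Q}(Z)$. Let $|\nabla v|$ be the minimal weak upper gradient of $v\in W$. After a bi-Lipschitz change of metric we may assume that $Z$ is geodesic. Then, by \cite{KZ} and \cite[Chapter 9]{HKST}, there is $\sigma\in[1,Q)$ such that for all $v\in W$ and all balls $B$ of radius $r\leq2$,
\begin{equation}\label{eq:PI}
\av{|v-\av vB|}{B}\lesssim r\,\av{|\nabla v|^\sigma}{B}^{1/\sigma}\lesssim\|\nabla v\|_Q .
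\end{equation}

For a Lipschitz map $f$ defined on a set $A$, put $\Lip f(\xi)=\limsup_{A\ni\zeta\to\xi}d(f(\xi),f(\zeta))/d(\xi,\zeta)$. At a density point of $A$ this number does not change if $f$ is replaced by a Lipschitz extension. We use the following standard facts; see \cite{HKST}.
\begin{enumerate}
\item[(W1)] A Lipschitz function $u$ lies in $W$, and $|\nabla u|\leq\Lip u$. If two functions in $W$ agree a.e.\ on a Borel set, then so do their minimal weak upper gradients.
\item[(W2)] Suppose $v_j\in W$ are uniformly bounded, $v_j\to v$ a.e., $|\nabla v_j|\leq g_j$, and $g_j\to g$ weakly in $L^Q$. Then $v\in W$ and $|\nabla v|\leq g$.
\item[(W3)] Each $v\in W$ is the a.e.\ limit of uniformly bounded Lipschitz functions $u_j$ with $\|\Lip u_j\|_Q\lesssim\|\nabla v\|_Q$. (Discrete convolutions have this property, by \eqref{eq:PI}.)
\end{enumerate}

\subsection{Hyperbolic cones}
The cone of Bonk and Schramm \cite{BS} over $Z$ is $X=Z\times(0,1]$ with the metric
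\[
d_X\big((z,r),(z',r')\big)=2\log\frac{d(z,z')+\max(r,r')}{\sqrt{rr'}} .
\]
Thus two points are at bounded distance exactly when $r\asymp r'$ and $d(z,z')\lesssim r$. The cone $X'$ over $Z'$ is defined likewise. By \cite[Sections 6--8]{BS}, the cones are quasi-isometric to $G$ and $G'$. Moreover, every QS embedding $Z\to Z'$ is the boundary map of a quasi-isometric embedding $X\to X'$, and it is onto if and only if the latter is a quasi-isometry.

For $x=(z,r)\in X$ we write $B_x=B(z,r)$ and $\av vx=\av v{B_x}$. We let $\mu_x$ be the restriction of $\mu$ to $B_x$, normalized to have mass $1$.

\subsection{Quasi-M\"obius maps}
Put $[a,b,c,e]=\frac{d(a,c)\,d(b,e)}{d(a,e)\,d(b,c)}$. An embedding $f$ is \emph{$\eta$-quasi-M\"obius}, where $\eta$ is a homeomorphism of $[0,\infty)$, if $[fa,fb,fc,fe]\leq\eta([a,b,c,e])$ for all quadruples of distinct points. For compact spaces the quasi-M\"obius and the QS homeomorphisms are the same. There are $\eta$ and $\tau>0$ such that $G$ acts on $Z$ by $\eta$-quasi-M\"obius homeomorphisms, and every triple of distinct points is sent by some element of $G$ to a $\tau$-separated triple \cite{Pau,BK02}. We choose $\eta$ and $\tau$ which also work for $G'$.

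\begin{lemma}[{\cite[Lemma 2.1]{BK02}}]\label{lem:BK}
Let $f_n:D_n\to Z'$ be uniformly quasi-M\"obius maps on sets $D_n\subset Z$, each taking some $\tau$-separated triple to a $\tau$-separated triple. Suppose $D_n\to Z$ and $f_n(D_n)\to Z'$ in the Hausdorff distance. Then a subsequence converges uniformly to a quasi-M\"obius homeomorphism $Z\to Z'$.
\end{lemma}

\subsection{Centers of measures}
Choose $N$ so that each ball $B(w,2\rho)\subset Z'$ is covered by $N$ closed balls of radius $\rho/2$, and put $\kappa=1/(N+1)$. A point $(w,\rho)\in X'$ is a \emph{center} of a probability measure $\nu$ on $Z'$ if
\[
\nu(\overline B(w,\rho))\geq\kappa\quad\text{and}\quad\nu(Z'\setminus B(w,2\rho))\geq\kappa .
\]
Every $\nu$ without atoms has a center. Indeed, the infimum $\rho_0$ of the radii of closed balls of mass at least $\kappa$ is positive. If $\overline B(w,\rho)$ is such a ball with $\rho<2\rho_0$, then $\nu(B(w,2\rho))\leq N\kappa=1-\kappa$.

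We say that a nonnegative $g\in L^Q(Z)$ \emph{controls} a Borel map $F:Z\to Z'$ \emph{with constant $K$} if the following two conditions hold.
\begin{enumerate}
\item[(C1)] $u\circ F\in W$ and $|\nabla(u\circ F)|\leq g$ for every $1$-Lipschitz $u:Z'\to\mathbb R$.
\item[(C2)] $\int_{F^{-1}(B(w,t))}g^Q\,d\mu\leq Kt^Q$ for every ball $B(w,t)\subset Z'$.
\end{enumerate}

\begin{lemma}\label{lem:mass}
Suppose $g$ controls $F$ with constant $K$. Let $x=(z,r)\in X$, and let $(w,\rho)$ be a center of $F_*\mu_x$. Then $\rho\lesssim r\av{g^\sigma}x^{1/\sigma}$. Moreover, there are $\theta,c>0$, depending only on $K$ and the spaces, such that every Borel set $A$ with $\mu_x(A)\geq1-\theta$ satisfies
\[
\int_{A\cap F^{-1}(B(w,2\rho))}g^Q\,d\mu\geq c\rho^Q .
\]
\end{lemma}

\begin{proof}
Let $u=\min(d(\cdot,w),2\rho)$ and $U=F^{-1}(B(w,2\rho))$. The sets $\{u\circ F\leq\rho\}$ and $\{u\circ F=2\rho\}$ both have $\mu_x$-measure at least $\kappa$. So the mean oscillation of $u\circ F$ on $B_x$ is at least $\kappa\rho$. By (C1) and (W1) we have $|\nabla(u\circ F)|\leq g1_U$, and \eqref{eq:PI} gives
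\[
\rho\lesssim r\av{g^\sigma1_U}x^{1/\sigma}.
\]
This proves the first claim. Now split $U$ into $U\cap A$ and $U\setminus A$. H\"older's inequality and (C2) give
\[
\rho\lesssim\Big(\int_{U\cap A}g^Q\,d\mu\Big)^{1/Q}+\theta^{\frac1\sigma-\frac1Q}K^{1/Q}\rho .
\]
For small $\theta$ the last term can be absorbed into the left side.
\end{proof}

\section{Coarse embeddings have Sobolev boundary maps}\label{sec:boundary}

Let $\calS(Z,Z')$ be the set of Borel maps $F:Z\to Z'$ with the following properties.
\begin{enumerate}
\item[(S1)] There are Borel sets $A_1\subset A_2\subset\cdots$, whose union $Z_F$ has full measure, such that $F$ is bi-Lipschitz on each $A_M$.
\item[(S2)] $u\circ F\in W$ for every Lipschitz function $u$ on $Z'$.
\end{enumerate}
Such a map is injective on $Z_F$, and preimages of null sets are null.

\begin{proposition}\label{prop:boundary}
For every coarse embedding $\varphi:X\to X'$ there is $F\in\calS(Z,Z')$ such that, for each $x\in X$, every center of $F_*\mu_x$ is within distance $C$ of $\varphi(x)$. The constant $C$ depends only on the spaces and on $\alpha$ and $L$ in \eqref{eq:coarse}.
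\end{proposition}

The rest of this section proves the proposition. In Subsections \ref{sub:def} and \ref{sub:centers} the constants depend only on the spaces, $\alpha$ and $L$. After that they may depend on $\varphi$.

\subsection{Definition of the boundary map}\label{sub:def}
Write $\varphi(x)=(w_x,s_x)$. For $n\geq0$ choose a maximal $2^{-n}$-separated set $Z_n\subset Z$, and put $V_n=Z_n\times\{2^{-n}\}$ and $V=\bigcup_nV_n$. For $\xi\in Z$ choose, in a Borel way, a point $x_n(\xi)=(z,2^{-n})\in V_n$ with $d(z,\xi)\leq2^{-n}$. Write $\varphi(x_n(\xi))=(w_n(\xi),s_n(\xi))$.

The upper bound in \eqref{eq:coarse} gives
\begin{equation}\label{eq:near}
s_x\asymp s_{x'}\quad\text{and}\quad d(w_x,w_{x'})\lesssim s_x\qquad\text{whenever } d_X(x,x')\lesssim1 .
\end{equation}
By the lower bound, a set of bounded diameter in $X'$ contains $\varphi(x)$ for only boundedly many $x\in V$. Since $Z'$ is $Q$-regular, it follows that for $w\in Z'$ and $0<s\leq t$,
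\begin{equation}\label{eq:count}
\#\{x\in V: s/2<s_x\leq s,\ d(w_x,w)\leq t\}\lesssim(t/s)^Q .
\end{equation}

Let $a:V\to[0,\infty)$, and let $x=(z,r)$ with $2^{-n}\leq r<2^{1-n}$. Each fiber of the map $x_m$ has $\mu_x$-measure $\lesssim2^{(n-m)Q}$. So H\"older's inequality gives
\begin{equation}\label{eq:tele}
\int\sum_{m\geq n}a(x_m(\xi))\,d\mu_x(\xi)\lesssim\sum_{m\geq n}2^{(n-m)/2}\|a\|_{\ell^{2Q}(V)}\lesssim\|a\|_{\ell^{2Q}(V)} .
\end{equation}
By \eqref{eq:count} the function $x\mapsto s_x$ belongs to $\ell^{2Q}(V)$. Hence $\sum_ms_m(\xi)<\infty$ for a.e.\ $\xi$. For such $\xi$, by \eqref{eq:near}, the limit $F(\xi)=\lim_mw_m(\xi)$ exists and
\begin{equation}\label{eq:tail}
d(F(\xi),w_n(\xi))\lesssim\sum_{m\geq n}s_m(\xi).
\end{equation}
On the remaining null set we let $F$ be constant.

\subsection{Location of the centers}\label{sub:centers}
Fix $w\in Z'$ and $0<t_1<t_2$. For $(w',s)\in Z'\times[0,1]$ put $T(w',s)=d(w',w)+s$, and let $h$ be the function $\log T$ truncated to the interval $[\log t_1,\log t_2]$.

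Suppose $x\in V$ and $d_X(x,x')\lesssim1$. By \eqref{eq:near} the numbers $T(\varphi x)$ and $T(\varphi x')$ are comparable and differ by $O(s_x)$. Hence, for a suitable constant $C$, we have $|h(\varphi x)-h(\varphi x')|\lesssim a(x)$, where
\[
a(x)=\begin{cases}s_x/T(\varphi x)&\text{if }t_1/C\leq T(\varphi x)\leq Ct_2,\\0&\text{otherwise.}\end{cases}
\]
By \eqref{eq:count}, each dyadic range of values of $T(\varphi x)$ contributes $O(\sum_{j\geq0}2^{jQ}2^{-2jQ})=O(1)$ to $\sum_Va^{2Q}$.

Now let $x\in X$ be arbitrary, with $n$ as in \eqref{eq:tele}. For $\xi\in B_x$, consecutive terms of the sequence $x,x_n(\xi),x_{n+1}(\xi),\dots$ are at bounded distance. Summing the increments of $h\circ\varphi$ and using \eqref{eq:tele}, we get
\[
\int|h(F(\xi),0)-h(\varphi x)|\,d\mu_x(\xi)\lesssim\big(1+\log(t_2/t_1)\big)^{1/(2Q)} .
\]
Let $\nu=F_*\mu_x$ and $\Lambda>1$. We apply this estimate twice. First take $t_2=d(w_x,w)+s_x$ and $t_1=t_2/\Lambda$. Then take $w=w_x$, $t_1=s_x$ and $t_2=\Lambda s_x$. The results are
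\begin{equation}\label{eq:spread}
\nu\Big(\overline B\Big(w,\frac{d(w_x,w)+s_x}\Lambda\Big)\Big)\leq\eps(\Lambda),\qquad
\nu\big(Z'\setminus B(w_x,\Lambda s_x)\big)\leq\eps(\Lambda),
\end{equation}
where $\eps(\Lambda)=C(1+\log\Lambda)^{1/(2Q)}/\log\Lambda$ tends to $0$ as $\Lambda\to\infty$. In particular $\nu$ has no atoms.

Fix $\Lambda$ with $\eps(\Lambda)<\min(\kappa,1/4)$, and let $(w,\rho)$ be a center of $\nu$. The first inequality in \eqref{eq:spread} gives $d(w_x,w)+s_x<\Lambda\rho$. The ball $B(w_x,\rho/2)$ misses one of the sets $\overline B(w,\rho)$ and $Z'\setminus B(w,2\rho)$, so the second inequality gives $\rho/2<\Lambda s_x$. Thus $(w,\rho)$ is at bounded distance from $\varphi(x)$, as required. It remains to prove (S1) and (S2).

\subsection{The Sobolev estimate}
By \eqref{eq:near} we have $\log(1/s_x)\lesssim n$ for $x\in V_1\cup\dots\cup V_n$. So for these $x$ the numbers $s_x$ lie in $O(n)$ dyadic ranges. Applying \eqref{eq:count} in each range, we obtain
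\begin{equation}\label{eq:cesaro}
\frac1n\sum_{m=1}^n\ \sum_{\substack{x\in V_m\\ s_x\leq t,\ d(w_x,w)\leq2t}}s_x^Q\lesssim t^Q\qquad(w\in Z',\ t>0).
\end{equation}
Put $g_n=\frac1n\sum_{m=1}^n2^ms_m$. Since $\int(2^ms_m)^Qd\mu\lesssim\sum_{x\in V_m}s_x^Q$, Jensen's inequality and \eqref{eq:cesaro} with $t=1$ show that $(g_n)$ is bounded in $L^Q$. Let $g_\infty$ be the weak limit of a subsequence.

For each $m$ take a partition of unity $(\chi_x)_{x\in V_m}$ such that $\chi_x$ is $C2^m$-Lipschitz and is supported in the double of $B_x$. Given a $1$-Lipschitz function $u$ on $Z'$, put $u_m=\sum_{x\in V_m}u(w_x)\chi_x$. By \eqref{eq:near},
\[
|u_m-u\circ w_m|\lesssim s_m\quad\text{and}\quad\Lip u_m\lesssim2^ms_m .
\]
So the averages $\frac1n\sum_{m=1}^nu_m$ converge boundedly a.e.\ to $u\circ F$, and their gradients are $\lesssim g_n$. By (W2), a constant multiple $g$ of $g_\infty$ satisfies (C1). This proves (S2).

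To check (C2), let $A\subset F^{-1}(B(w,t))$ be a Borel set on which $w_m\to F$ and $s_m\to0$ uniformly. For all large $m$ we have $s_m\leq t$ and $d(w_m,w)\leq2t$ on $A$. Jensen's inequality and \eqref{eq:cesaro} now give $\limsup_n\int_Ag_n^Q\,d\mu\lesssim t^Q$, and hence $\int_Ag^Q\,d\mu\lesssim t^Q$. By Egorov's theorem such sets exhaust $F^{-1}(B(w,t))$ up to a null set. Therefore $g$ controls $F$.

\subsection{Bi-Lipschitz pieces}
By the second claim of Lemma \ref{lem:mass}, the set $\{g=0\}$ has $\mu_x$-measure less than $1-\theta$ for every $x$. So it has no density points, and $g>0$ a.e.

Let $\xi$ be a Lebesgue point of $g^\sigma$ with $g(\xi)>0$. Put $x=(\xi,2^{-n})$, so that $s_x\asymp s_n(\xi)$. The centers of $F_*\mu_x$ are at bounded distance from $\varphi(x)$, so the first claim of Lemma \ref{lem:mass} gives $s_x\lesssim2^{-n}\av{g^\sigma}x^{1/\sigma}$. Hence the sequence $2^ns_n(\xi)$ is bounded above.

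For the opposite bound, note that $\mu_x\{g\geq g(\xi)/2\}\geq3/4$ when $n$ is large. By \eqref{eq:spread}, the set $F^{-1}(B(w_x,\Lambda s_x))$ also has $\mu_x$-measure at least $3/4$. So (C2) gives $g(\xi)^Q2^{-nQ}\lesssim s_x^Q$ for large $n$. We conclude that the Borel sets
\[
A_M=\{\xi:M^{-1}\leq2^ns_n(\xi)\leq M\text{ for all }n\geq0\}
\]
cover almost all of $Z$.

For $\xi\in A_M$, by \eqref{eq:tail}, the points $\varphi(x_n(\xi))$ and $(F(\xi),2^{-n})$ are within a distance depending only on $M$ and $\varphi$. Let $\xi,\zeta\in A_M$. If $d(\xi,\zeta)\leq2^{-n}$, then the upper bound in \eqref{eq:coarse} gives $d(F(\xi),F(\zeta))\lesssim_M2^{-n}$. If $d(F(\xi),F(\zeta))\leq2^{-n}$, then the lower bound shows that $d_X(x_n(\xi),x_n(\zeta))\lesssim_M1$, and so $d(\xi,\zeta)\lesssim_M2^{-n}$. Thus $F$ is bi-Lipschitz on $A_M$. This proves (S1) and Proposition \ref{prop:boundary}. \qed

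\section{A distortion bound independent of the map}\label{sec:distortion}

If $f$ is bi-Lipschitz on a Borel set $A\subset Z$, we write $J_f$ for the density of the measure $E\mapsto\mu(f(E\cap A))$ with respect to $\mu$.

\begin{proposition}\label{prop:distortion}
Let $A\subset Z$ be a Borel set of positive measure, and let $f:A\to Z'$ be bi-Lipschitz.
\begin{enumerate}
\item[(a)] The spaces $Z$ and $Z'$ are QS equivalent.
\item[(b)] Suppose $Z'=Z$, and $G$ is rigid or $Q<2$. Then $(\Lip f)^Q\leq C_0J_f$ a.e.\ in $A$, where $C_0$ does not depend on $f$ or $A$.
\end{enumerate}
\end{proposition}

Call $\xi\in A$ \emph{good} if it is a density point of $A$ and $f(\xi)$ is a density point of $f(A)$. Almost every point of $A$ is good. Part (b) will follow from the next lemma.

\begin{lemma}\label{lem:dilatation}
Under the assumptions of (b) there is $H$, independent of $f$ and $A$, such that a.e.\ $\xi\in A$ has the following property. If $a_n,b_n\in A\setminus\{\xi\}$ tend to $\xi$ and $d(\xi,a_n)\leq d(\xi,b_n)$, then
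\[
\limsup_{n\to\infty}\frac{d(f(\xi),f(a_n))}{d(f(\xi),f(b_n))}\leq H .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:distortion}(b), assuming Lemma \ref{lem:dilatation}]
Let $\xi$ be a good point as in the lemma, at which $\mu(f(A\cap B(\xi,r)))/\mu(B(\xi,r))\to J_f(\xi)$ as $r\to0$. Choose $a_n\to\xi$ realizing $\Lip f(\xi)$. Put $r_n=d(\xi,a_n)$ and $t_n=d(f(\xi),f(a_n))/(2H)$. For large $n$,
\[
f(A)\cap B(f(\xi),t_n)\subset f(A\cap B(\xi,r_n)).
\]
Otherwise, for infinitely many $n$, there would be $b_n\in A$ with $d(\xi,b_n)\geq r_n$ and $d(f(\xi),f(b_n))<t_n$. These points tend to $\xi$, contrary to the lemma. Since $\xi$ is good, the set on the left has measure $\gtrsim t_n^Q$ for large $n$. Dividing by $\mu(B(\xi,r_n))$, we get $J_f(\xi)\gtrsim(\Lip f(\xi)/2H)^Q$.
\end{proof}

\subsection{Blowing up}\label{sub:blow}
Fix a good point $\xi$, a point $\omega\in A\setminus\{\xi\}$, and a sequence $b_n\in A\setminus\{\xi,\omega\}$ tending to $\xi$. Put $r_n=d(\xi,b_n)$. Choose $\gamma_n\in G$ and $\gamma_n'\in G'$ which make the triples $(\xi,b_n,\omega)$ and $(f(\xi),f(b_n),f(\omega))$, respectively, $\tau$-separated.

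We claim that $\gamma_n(A)\to Z$ in the Hausdorff distance. Since $\gamma_n\omega\in\gamma_n(A)$, it suffices to fix $\eps>0$ and to approximate any sequence $\gamma_nz_n$ with $d(\gamma_nz_n,\gamma_n\omega)\geq\eps$. We have $[\gamma_n\xi,\gamma_n\omega,\gamma_nz_n,\gamma_nb_n]\leq1/(\tau\eps)$. Therefore $[\xi,\omega,z_n,b_n]$ is bounded, and $d(\xi,z_n)=O(r_n)$. As $\xi$ is a density point, there are $y_n\in A$ with $d(y_n,z_n)=o(r_n)$. Choose $e_n\in\{\xi,b_n\}$ with $d(z_n,e_n)\geq r_n/2$. Then $[z_n,\omega,y_n,e_n]\to0$, and
\[
\tau\,d(\gamma_nz_n,\gamma_ny_n)\leq\eta([z_n,\omega,y_n,e_n])\to0 .
\]
This proves the claim. In the same way $\gamma_n'(f(A))\to Z'$.

By Lemma \ref{lem:BK}, a subsequence of the maps $\gamma_n'\circ f\circ\gamma_n^{-1}$ converges to a quasi-M\"obius homeomorphism $f_\infty:Z\to Z'$. This proves Proposition \ref{prop:distortion}(a).

\subsection{Proof of Lemma \ref{lem:dilatation} for rigid groups}
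Let $\eta_0$ be a common distortion function for the QS homeomorphisms of $Z$. Let $\xi$ be good, pass to a subsequence realizing the upper limit in the lemma, and apply Subsection \ref{sub:blow}. We may assume that $\gamma_n(\xi,\omega,a_n,b_n)$ converges to a quadruple $(\xi^*,\omega^*,a^*,b^*)$. The points $\xi^*,\omega^*,b^*$ are distinct. For large $n$ we have $[\xi,\omega,a_n,b_n]\leq2$, so
\[
d(\xi^*,a^*)\,d(\omega^*,b^*)\leq\eta(2)\,d(\xi^*,b^*)\,d(\omega^*,a^*).
\]
Thus $a^*\neq\omega^*$. The cross-ratio is therefore continuous at the limit quadruple, and its value there is at most $\eta(2)$. The same continuity holds at the image quadruple under $f_\infty$, where the value is at most $\eta_0(\eta(2))$. Applying $(\gamma_n')^{-1}$, we find that for large $n$
\[
[f(\xi),f(\omega),f(a_n),f(b_n)]\leq H:=\eta\big(\eta_0(\eta(2))+1\big).
\]
The left side is asymptotic to the ratio in the lemma. \qed

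\subsection{Proof of Lemma \ref{lem:dilatation} for $Q<2$}
It suffices to prove that $\Lip f(\xi)\cdot\Lip(f^{-1})(f(\xi))\leq H$ for a.e.\ $\xi\in A$.

By Cheeger's theorem \cite{Ch}, almost all of $Z$ is covered by countably many charts $(U,\pi)$. Here $U$ is a Borel set of positive measure and $\pi:Z\to\mathbb R^k$ is Lipschitz, with $k\geq1$. For each Lipschitz function $u$ and a.e.\ $\xi\in U$ there is a unique vector $du(\xi)$ such that
\[
u(\zeta)-u(\xi)=du(\xi)\cdot(\pi(\zeta)-\pi(\xi))+o(d(\xi,\zeta)).
\]
By \cite{DMR}, the measure $\pi_*(\mu|_U)$ is absolutely continuous with respect to Lebesgue measure. Hence $k\leq Q$, and so $k=1$. It follows that $\Lip\pi>0$ and $\Lip u=|du|\Lip\pi$ a.e.\ in $U$.

After decomposing $A$ we may assume that $A$ lies in a chart $(U,\pi)$ and $f(A)$ in a chart $(U',\pi')$. Put $\lambda=\Lip(\pi'\circ f)/((\Lip\pi')\circ f)$. The expansion above gives, for each Lipschitz $u$,
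\begin{equation}\label{eq:chain}
\Lip(u\circ f)=\lambda\cdot(\Lip u)\circ f\quad\text{a.e.\ in }A .
\end{equation}
Define $\lambda'$ in the same way for $f^{-1}$. Applying \eqref{eq:chain} to an extension of $\pi\circ f^{-1}$ shows that $\lambda\cdot(\lambda'\circ f)=1$ a.e. By symmetry it is now enough to show that $\Lip f\leq C\lambda$ a.e., with $C$ depending only on $Z$.

Let $\ell$ be the Lipschitz constant of $f$, and let $(w_i)$ be dense in $Z$. Extend each function $d(f(\cdot),w_i)$ to an $\ell$-Lipschitz function $f_i$ on $Z$. By \eqref{eq:chain}, $|\nabla f_i|\leq g:=\lambda1_A+\ell1_{Z\setminus A}$ for all $i$. Let $\xi\in A$ be a Lebesgue point of $g^\sigma$. Fix $j\geq1$, let $\zeta\in A$, and put $t=d(\xi,\zeta)$. Apply \eqref{eq:PI} to $B(\xi,2t)$ and to the balls of radii $t,t/2,\dots,2^{-j}t$ about $\xi$ and $\zeta$. The means of $g^\sigma$ over these finitely many balls tend to $\lambda(\xi)^\sigma$ as $t\to0$. Telescoping gives
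\[
d(f(\xi),f(\zeta))=\sup_i|f_i(\xi)-f_i(\zeta)|\leq Ct\big(\lambda(\xi)+o(1)\big)+2^{1-j}\ell t ,
\]
with $C$ independent of $j$. Let $t\to0$ and then $j\to\infty$. \qed

\section{Coarse self-embeddings are coarsely onto}\label{sec:onto}

In this section $G'=G$ and $Z'=Z$, and $G$ is rigid or $Q<2$. Write $\calS=\calS(Z,Z)$. For each $F\in\calS$ and $x\in X$ choose a center $\widehat F(x)$ of the non-atomic measure $F_*\mu_x$. This defines a map $\widehat F:X\to X$.

\begin{theorem}\label{thm:onto}
There is $D$ such that for every $F\in\calS$, each point of $X$ is within distance $D$ of $\widehat F(X)$.
\end{theorem}

It is essential that all constants below, unless indicated otherwise, depend only on $G$ and $Z$ and not on the elements of $\calS$ involved.

\subsection{Uniform estimates}

\begin{lemma}\label{lem:uniform}
The set $\calS$ is closed under composition. There are $\theta,c>0$ such that the following hold for all $F\in\calS$, $v\in W$ and $x\in X$.
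\begin{enumerate}
\item[(a)] $v\circ F\in W$ and $\|\nabla(v\circ F)\|_Q\lesssim\|\nabla v\|_Q$.
\item[(b)] If $\widehat F(x)=(w,\rho)$ and $A\subset Z_F$ is Borel with $\mu_x(A)\geq1-\theta$, then $\mu(F(A)\cap B(w,2\rho))\geq c\rho^Q$.
\item[(c)] $|\av{v\circ F}x-\av v{\widehat F(x)}|\lesssim\|\nabla v\|_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $J_F$ on the sets $A_M$ of (S1), and put $g=(C_0J_F)^{1/Q}$. Since $F$ is injective on $Z_F$, we have $\int_Ag^Q\,d\mu=C_0\,\mu(F(A))$ for Borel sets $A\subset Z_F$. If $u$ is Lipschitz, then $u\circ F$ agrees on $A_M$ with a Lipschitz function on $Z$. So (S2), (W1) and Proposition \ref{prop:distortion}(b) give
\[
|\nabla(u\circ F)|\leq\big((\Lip u)\circ F\big)\,g\quad\text{a.e.}
\]
Thus $g$ controls $F$ with a constant independent of $F$, and (b) follows from Lemma \ref{lem:mass}.

A change of variables gives $\|\nabla(u\circ F)\|_Q\lesssim\|\Lip u\|_Q$. Since preimages of null sets under $F$ are null, (W3) and (W2) now give (a). By (a), a composition of two maps in $\calS$ satisfies (S2). It satisfies (S1) as well, again because preimages of null sets are null.

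For (c), put $m=\av{v\circ F}x$. By (a), \eqref{eq:PI} and Chebyshev's inequality, $|v\circ F-m|\lesssim\|\nabla v\|_Q$ on a set of $\mu_x$-measure at least $1-\theta$. By (b), $|v-m|\lesssim\|\nabla v\|_Q$ on a subset of $B(w,2\rho)$ of measure at least $c\rho^Q$. By \eqref{eq:PI} on $B(w,2\rho)$, the means of $v$ over this subset and over $B(w,\rho)$ differ by $O(\|\nabla v\|_Q)$.
\end{proof}

These estimates are most easily used through the pseudometric
\[
\delta(x,y)=\sup\{|\av vx-\av vy|:v\in W,\ \|\nabla v\|_Q\leq1\}
\]
on $X$. The next lemma shows that a bound on $\delta$ is equivalent to a bound on $d_X$.

\begin{lemma}\label{lem:separate}
We have $\delta\lesssim1+d_X$. For each $\eps>0$ there is $D_\eps$ such that, whenever $d_X(x,y)\geq D_\eps$, some $v\in W$ satisfies
\[
0\leq v\leq1,\qquad\|\nabla v\|_Q\leq\eps,\qquad\av vx\leq\eps,\qquad\av vy\geq1-\eps .
\]
In particular $\delta(x,y)\geq(1-2\eps)/\eps$ for such $x$ and $y$.
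\end{lemma}

\begin{proof}
Any $x$ and $y$ are joined by a chain of $O(1+d_X(x,y))$ steps of bounded length. By \eqref{eq:PI} each step changes the mean of $v$ by $O(\|\nabla v\|_Q)$. This proves the first claim.

Let $x=(z,r)$ and $y=(z',r')$. Replacing $v$ by $1-v$ if necessary, we may assume $r\leq r'$. Put $t=d(z,z')+r'$ and $\Lambda=t/r$, so that $2\log\Lambda\geq d_X(x,y)$. Let
\[
v=\min\Big(1,\ \frac{\log^+(d(\cdot,z)/r)}{\log\sqrt\Lambda}\Big).
\]
Then $v=0$ on $B_x$ and $v=1$ outside $B=B(z,t/\sqrt\Lambda)$. Summing over dyadic annuli gives $\|\nabla v\|_Q^Q\lesssim(\log\Lambda)^{1-Q}$. If $r'\geq t/4$, then $\mu_y(B)\lesssim\Lambda^{-Q/2}$. If $r'<t/4$ and $\Lambda\geq4$, then $B$ is disjoint from $B_y$. So $v$ works when $\Lambda$ is large.
\end{proof}

We write $x\approx y$ if $\delta(x,y)\lesssim1$. By Lemma \ref{lem:uniform}(a) and (c), for $F,F'\in\calS$ we have
\begin{equation}\label{eq:action}
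\delta(\widehat Fx,\widehat Fy)\lesssim\delta(x,y)+1,\qquad\widehat{F'\circ F}(x)\approx\widehat{F'}(\widehat Fx),\qquad\widehat{\mathrm{id}}(x)\approx x .
\end{equation}
For example, the middle relation holds because, when $\|\nabla v\|_Q\leq1$, consecutive terms of the list
\[
\av v{\widehat{F'\circ F}(x)},\qquad\av{v\circ F'\circ F}x,\qquad\av{v\circ F'}{\widehat Fx},\qquad\av v{\widehat{F'}(\widehat Fx)}
\]
differ by $O(1)$.

A fixed quasi-isometry $G\to X$ turns the left translations of $G$ into quasi-isometries of $X$ with uniform constants. These move any point to within a bounded distance of any other. Applying Proposition \ref{prop:boundary} to them, we obtain:
\begin{equation}\label{eq:homog}
\text{for all }x,y\in X\text{ there is }E\in\calS\text{ with }\widehat E(y)\approx x .
\end{equation}

\subsection{Returning to a base point}

\begin{lemma}\label{lem:return}
Let $F\in\calS$, $x\in X$ and $o=\widehat F(x)$. There are $E_1,E_2,\ldots\in\calS$ such that the maps
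\[
P_{j,k}=(F\circ E_k)\circ(F\circ E_{k-1})\circ\dots\circ(F\circ E_{j+1}),\qquad P_{k,k}=\mathrm{id},
\]
satisfy $\widehat{P_{j,k}}(o)\approx o$ for all $0\leq j\leq k$, and $\widehat{E_k}(o)\approx x$ for all $k\geq1$. The constants do not depend on $j$ and $k$.
\end{lemma}

\begin{proof}
Given $E_1,\dots,E_{k-1}$, use \eqref{eq:homog} to choose $E_k$ with $\widehat{E_k}(\widehat{P_{0,k-1}}(o))\approx x$. Regard $P_{0,k}$ as the composition of the three maps $F$, $E_k$ and $P_{0,k-1}$. Then \eqref{eq:action} gives $\widehat{P_{0,k}}(o)\approx\widehat F(x)=o$. No inductive estimate was used here, so the errors do not accumulate. Finally,
\[
\widehat{P_{j,k}}(o)\approx\widehat{P_{j,k}}\big(\widehat{P_{0,j}}(o)\big)\approx\widehat{P_{0,k}}(o)\approx o,\qquad
\widehat{E_k}(o)\approx\widehat{E_k}\big(\widehat{P_{0,k-1}}(o)\big)\approx x.\qedhere
\]
\end{proof}

\subsection{Distant points have distant images}

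\begin{lemma}\label{lem:proper}
For every $R$ there is $D(R)$ such that, for all $F\in\calS$, the inequality $\delta(\widehat Fx,\widehat Fy)\leq R$ implies $d_X(x,y)\leq D(R)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:return} to $F$ and $x$, and write $o=(z_o,r_o)$. Fix an integer $n$, to be chosen below. For $1\leq j\leq n$ and $j<k\leq n$ put
\[
F_j=P_{j,n}\circ F,\qquad T_{jk}=E_k\circ P_{j,k-1}\circ F .
\]
Then $F_j=F_k\circ T_{jk}$. Since $\delta(\widehat Fy,o)\leq R$, Lemma \ref{lem:return} and \eqref{eq:action} give a constant $R'$, depending on $R$ but not on $n$, such that
\begin{equation}\label{eq:positions}
\delta(\widehat{F_j}(y),o)\leq R',\qquad\delta(\widehat{T_{jk}}(y),x)\leq R' .
\end{equation}

Suppose $d_X(x,y)\geq D_\eps$, and let $v$ be the function from Lemma \ref{lem:separate}. Then $\mu_y\{v<1/2\}\leq2\eps$. By Lemma \ref{lem:uniform}(c) and \eqref{eq:positions},
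\[
\av{v\circ T_{jk}}y\leq\av vx+(R'+C)\eps\leq(1+R'+C)\eps .
\]
Hence, if $\eps$ is small enough in terms of $n$ and $R$, each of the sets
\[
Y_j=\{v\geq1/2\}\cap\bigcap_{j<k\leq n}\{v\circ T_{jk}<1/2\}
\]
has $\mu_y$-measure at least $1-\theta$. After removing null sets we may assume that $Y_j\subset Z_{F_j}$ and $T_{jk}(Y_j)\subset Z_{F_k}$.

For $j<k$ the sets $T_{jk}(Y_j)$ and $Y_k$ are disjoint, because $v<1/2$ on the first and $v\geq1/2$ on the second. The map $F_k$ is injective on $Z_{F_k}$. So the sets $F_1(Y_1),\dots,F_n(Y_n)$ are pairwise disjoint.

By \eqref{eq:positions} and Lemma \ref{lem:separate}, the distances $d_X(\widehat{F_j}(y),o)$ are bounded in terms of $R$. By Lemma \ref{lem:uniform}(b), there is therefore a constant $C_R$ such that each $F_j(Y_j)$ meets $B(z_o,C_Rr_o)$ in a set of measure at least $r_o^Q/C_R$. Disjointness forces $n\leq N_R$, where $N_R$ depends only on $R$.

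Choose $n>N_R$, and then choose $\eps$ as above. The assumption $d_X(x,y)\geq D_\eps$ has led to a contradiction, so $D(R)=D_\eps$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:onto}]
Let $y\in X$. Apply Lemma \ref{lem:return} to $F$ and any $x\in X$. For $0\leq j\leq n$ put $y_j=\widehat{P_{j,n}}(y)$. By \eqref{eq:action}, $\delta(y_j,o)\lesssim\delta(y,o)+1$. So the points $y_j$ lie in a $d_X$-bounded set independent of $n$. Such a set is totally bounded. Hence for large $n$ there are $j<k$ with $d_X(y_j,y_k)\leq1$, and so $y_j\approx y_k$.

Put $T=E_k\circ P_{j,k-1}$, so that $P_{j,n}=P_{k,n}\circ F\circ T$. Then
\[
\widehat{P_{k,n}}(y)=y_k\approx y_j\approx\widehat{P_{k,n}}\big(\widehat F(\widehat Ty)\big).
\]
Lemma \ref{lem:proper}, applied to $P_{k,n}$, bounds $d_X(y,\widehat F(\widehat Ty))$ by a constant depending only on $G$ and $Z$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

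\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard $\varphi$ as a coarse embedding $X\to X'$. Proposition \ref{prop:boundary} gives a bi-Lipschitz map from a subset of $Z$ of positive measure into $Z'$. By Proposition \ref{prop:distortion}(a), $Z$ and $Z'$ are QS equivalent. So there is a quasi-isometry $\psi:X'\to X$, which proves (a).

For (b), apply Proposition \ref{prop:boundary} to $\psi\circ\varphi$. We obtain $F\in\calS$ such that $\widehat F$ is at bounded distance from $\psi\circ\varphi$. By Theorem \ref{thm:onto}, the map $\psi\circ\varphi$ is coarsely onto, and hence so is $\varphi$. It therefore has a coarse inverse, which is again a coarse embedding. Since the spaces are quasi-geodesic, this inverse satisfies an affine upper bound. Thus $\varphi$ is a quasi-isometry.

Finally, a QS embedding of $Z$ into itself is the boundary map of a quasi-isometric embedding $X\to X$. By (b) the latter is a quasi-isometry, so the former is onto.
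\end{proof}

We use the following facts about Bourdon's buildings.

\begin{theorem}\label{thm:known}
Let $p,p'\geq5$ and $q,q'\geq3$.
\begin{enumerate}
\item[(a)] {\rm(\cite{Bou,BP99})} The boundary $\partial I_{p,q}$ is a Menger curve. It carries an Ahlfors $Q(p,q)$-regular metric which is QS equivalent to the visual metrics and supports a $(1,1)$-Poincar\'e inequality.
\item[(b)] {\rm(\cite{BP00,Xie})} Every quasi-isometry $I_{p,q}\to I_{p',q'}$ is at bounded distance from an isomorphism of buildings, which is an isometry.
\end{enumerate}
\end{theorem}

By (a), the group $\Gamma_{p,q}$ is $Q(p,q)$-Loewner. By (b), every QS homeomorphism of $\partial I_{p,q}$ is induced by an isometry. The isometries of a hyperbolic space act on its boundary by uniformly quasi-M\"obius maps, so $\Gamma_{p,q}$ is rigid.

\begin{proof}[Proof of Theorem \ref{thm:menger}]
By Theorem \ref{thm:main}, a QS embedding of $\partial I_{p,q}$ into itself is a homeomorphism. As just noted, it is then induced by an isometry.
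\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:buildings}]
Put $Q=Q(p,q)$ and $Q'=Q(p',q')\leq Q$. Raising the $Q'$-regular metric on $\partial I_{p',q'}$ to the power $Q'/Q$ gives a QS equivalent $Q$-regular metric. By Theorem \ref{thm:main}(b), $\varphi$ is a quasi-isometry. Now apply Theorem \ref{thm:known}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subgroups}]
The composition $\Gamma_{p,q}\to H\to\Gamma_{p,q}$ is a coarse embedding, so it is coarsely onto. Thus $H$ is coarsely dense in $\Gamma_{p,q}$, which means that it has finite index. A subgroup isomorphic to a finite index subgroup is quasi-isometric to $\Gamma_{p,q}$, and this gives the second claim.
\end{proof}

\section{Remarks and Open Problems}\label{sec:remarks}

\subsection{Incomparable Menger curves of one dimension}
The substitution
\[
(p,q)\mapsto\big((p-2)^2,\ (q-1)^2+1\big)
\]
doubles both $\log(q-1)$ and $\operatorname{arccosh}((p-2)/2)$, so it preserves $Q(p,q)$. Iterating it gives, for example, the pairs $(5,3),(9,5),(49,17),\dots$. By Theorem \ref{thm:buildings}, the corresponding boundaries form an infinite family of Loewner Menger curves of one conformal dimension, none of which embeds quasisymmetrically in another.

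\subsection{Carpet boundaries}
We do not settle the carpet case of \cite[Problem 1.11]{KL}. Merenkov \cite{Mer} points out the case of fundamental groups of compact hyperbolic $3$-manifolds with nonempty totally geodesic boundary. Their boundaries have Ahlfors regular conformal dimension less than $2$, and greater than $1$ by \cite{Mac}. So Theorem \ref{thm:main} shows that such a carpet is QS co-Hopfian whenever this dimension is attained. We know of no case in which attainment has been established.

\subsection{Loewner groups which are not rigid}
The alternative ``rigid or $Q<2$'' enters only through Lemma \ref{lem:dilatation}. That lemma fails for the round spheres $\mathbb S^n$ with $n\geq2$, which are nevertheless co-Hopfian. This suggests the following.

\begin{question}
Is every coarse embedding of a $Q$-Loewner hyperbolic group into itself a quasi-isometry?
\end{question}

\end{document}
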